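\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\nn}{{\mathbf n}}
\newcommand{\wl}{\widetilde{L}}
\newcommand{\lm}{\lambda}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{(\mathcal{T})}
\newcommand{\cN}{(\mathcal{N})}
\newcommand{\cS}{(\mathcal{S})}
\newcommand{\cL}{(\mathcal{L})}
\newcommand{\sys}{\mathfrak{s}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}

\begin{document}

\title[Kolmogorov's $Q$-matrix problem]{Laplacians on infinite graphs: instantaneous vertices and Kolmogorov's $Q$-matrix problem}
\author{Claude}
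\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which weighted directed graphs on a countable set occur as the derivative at time zero of a Markov semigroup. The weights need not be symmetric or summable, and any set of vertices may have infinite degree. This is Kolmogorov's $Q$-matrix problem. It was solved by Feller when all degrees are finite and by Williams when all degrees are infinite. We give necessary and sufficient conditions in the general case, for substochastic as well as for stochastic semigroups. The conditions involve only the weights and the exit and entrance boundaries of the set of vertices of finite degree.
\end{abstract}

\maketitle

\section{Introduction}

Analysis on discrete spaces rests on a correspondence between weighted graphs and Markov semigroups. In its best known form it says that the regular Dirichlet forms on a countable set are given by the symmetric, locally summable graphs \cite{KL}. Haeseler, Keller, Lenz and Wojciechowski \cite{HKLW} went beyond regular forms and asked which operators should count as Laplacians of a graph. For locally finite graphs they showed that the selfadjoint Markovian ones lie between the Dirichlet and the Neumann Laplacian. These operators were later described by boundary conditions \cite{KLSS}, see also the survey \cite{KLS}.

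Without symmetry and regularity, a semigroup still has a graph. Let $(P_t)$ be a semigroup of substochastic matrices on a countable set $V$ with $P_t(x,x)\to1$ as $t\to0$. By results of Doob \cite{Doob} and Kolmogorov \cite{Kol}, the derivatives
$$b(x,y)=P_0'(x,y)\in[0,\infty)\quad(x\neq y),\qquad d(x)=-P_0'(x,x)\in[0,\infty]$$
exist and satisfy $\sum_y b(x,y)\le d(x)$. We then say that the semigroup \emph{realizes} the graph $(b,d)$. A vertex is \emph{stable} if its degree $d(x)$ is finite and \emph{instantaneous} otherwise. Not every graph can be realized, and the following questions are known as Kolmogorov's $Q$-matrix problem:
\begin{itemize}
\item[(Q-1)] Which graphs $(b,d)$ are realized by a semigroup?
\item[(Q-2)] Which graphs are realized by an \emph{honest} semigroup, that is, one with $P_t1=1$?
\end{itemize}

If all vertices are stable, Feller's minimal semigroup is a realization \cite{Fel1}. For the further theory of this case see \cite{And,HG}. If all vertices are instantaneous, Williams \cite{Wil2} showed that two conditions, called (N) and (S), are necessary and sufficient. The mixed case begins with an example of Kolmogorov \cite{Kol}, taken up in \cite{Wil1,Reu}. Chen and Renshaw \cite{CR} gave criteria for conservative matrices with exactly one instantaneous vertex. We refer to \cite{Che,ZP} for further partial results. To our knowledge, no criterion for the general case has been found. The purpose of this paper is to answer (Q-1) and (Q-2) for all graphs.

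\smallskip

We describe the results in the order in which they appear.

Section~\ref{Framework} introduces the minimal chain on the stable vertices, its exits and its entrance laws. These objects are determined by $(b,d)$. They correspond to bounded solutions of $(\wl+1)u=0$, where $\wl$ is the formal Laplacian, and to summable solutions of the adjoint equation. We also prove an approximation lemma which allows us to correct the entries of a derivative one at a time.

\smallskip

The main result, Theorem~\ref{main}, is stated in Section~\ref{Graphs}. A realizable graph satisfies two basic conditions. The paths issuing from an instantaneous vertex do not use up too much time, and paths issuing from different instantaneous vertices end in essentially different places. Given these, the graph is realizable if and only if one of two further conditions holds. The first extends Williams' condition (S). The second has no counterpart in his theorem. It asks that each instantaneous vertex have one of three local properties: it has a return law, it is approachable, or it has a barrier. The same theorem answers (Q-2).

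\smallskip

Necessity is shown in Section~\ref{Necessity}. Following Williams, we work with hitting probabilities in the Ray--Knight compactification. The main new step is a description of the ideal points and the excursions of a realization when the analogue of (S) fails.

\smallskip

Sufficiency occupies Sections~\ref{Finite} and \ref{Sufficiency}. Our building block is the classical resolvent formula for finitely many boundary points, which goes back to Feller \cite{Fel2}, see also \cite{Chu}. In general it produces too many jumps. We show that each unwanted jump can be moved elsewhere by an arbitrarily small perturbation, and a category argument then removes all of them. In particular, we obtain Williams' theorem without using his construction.

\smallskip

Section~\ref{Examples} treats special cases and shows by examples that none of the alternatives in the theorem can be omitted. The standard facts on sample paths which we need are stated in Appendix~\ref{Ray}.

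\section{Framework and basic results}\label{Framework}

Let $V$ be a countably infinite set. A \emph{graph} over $V$ is a pair of maps $b\colon V\times V\to[0,\infty)$ and $d\colon V\to[0,\infty]$ with $b(x,x)=0$ and $\sum_yb(x,y)\le d(x)$ for all $x$. We put
$$S:=\{x: d(x)<\infty\},\qquad I:=V\setminus S.$$
For $x\in S$ and bounded $u$, the killing term and the formal Laplacian are
$$c(x):=d(x)-\sum_yb(x,y),\qquad \wl u(x):=\sum_yb(x,y)(u(x)-u(y))+c(x)u(x).$$
The graphs of \cite{HKLW} are included, with $I=\emptyset$, after dividing the weights at each vertex by its measure.

A \emph{resolvent} $R$ on a set $V_R\subseteq V$ is a family $(R_\lm)_{\lm>0}$ of non-negative matrices indexed by $V_R$ with
$$R_\lm-R_\alpha=(\alpha-\lm)R_\lm R_\alpha,\qquad \lm R_\lm1\le1,\qquad \lim_{\lm\to\infty}\lm R_\lm(x,x)=1.$$
It is \emph{honest} if $\lm R_\lm1=1$. The Laplace transform is a bijection between semigroups and resolvents which preserves honesty, and the graph of the semigroup is given by
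$$b_R(x,y)=\lim_{\lm\to\infty}\lm^2R_\lm(x,y)\quad(x\ne y),\qquad d_R(x)=\lim_{\lm\to\infty}\big(R_\lm(x,x)^{-1}-\lm\big),$$
see \cite[Chapter 1]{And}. These limits have monotone versions. For $x\ne y$ let
$$b_R^\lm(x,y):=\frac{R_\lm(x,y)}{R_\lm(x,x)R_\lm(y,y)-R_\lm(x,y)R_\lm(y,x)},\qquad d_R^\lm(x):=\frac1{R_\lm(x,x)}-\lm.$$
The denominators are positive, and by (A4) of Appendix~\ref{Ray}
\begin{equation}\label{mono}
b_R^\lm(x,y)\downarrow b_R(x,y),\qquad d_R^\lm(x)\uparrow d_R(x)\qquad\text{as }\lm\uparrow\infty .
\end{equation}

We extend resolvents by zero and let them act on row vectors in $\ell^1(V)$. A basic neighborhood of $R$ consists of all $R'$ with $V_{R'}\supseteq V_R$ and $\|R_1'(x,\cdot)-R_1(x,\cdot)\|_1<\eps$ for all $x$ in a given finite subset of $V_R$. We have
\begin{equation}\label{series}
R_\lm=\sum_{n\ge0}(\alpha-\lm)^nR_\alpha^{n+1}\qquad\text{for }|\alpha-\lm|<\alpha .
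\end{equation}
By repeated use of this series, the rows of every $R_\lm$ indexed by $V_R$ depend continuously on $R$.

\begin{lemma}\label{baire}(Approximation)
Let $(b,d)$ be a graph over $V$. Let $\mathcal C$ be a non-empty class of resolvents $R$ with $b_R\ge b$ and $d_R\le d$ on $V_R$. Assume that, for all $x\ne y$ in $V$ and $\eps>0$, the sets
\begin{gather*}
\{R\in\mathcal C: x,y\in V_R,\ b_R(x,y)<b(x,y)+\eps\},\\
\{R\in\mathcal C: x\in V_R,\ d_R(x)>\min\{d(x),1/\eps\}-\eps\}
\end{gather*}
are dense in $\mathcal C$. Then $(b,d)$ has a realization. It can be chosen honest if all members of $\mathcal C$ are honest.
\end{lemma}

\begin{proof}
By \eqref{mono} the two sets are open, so their intersection is dense. Let $(x_k,y_k)$ run through each pair of distinct vertices infinitely often. We can choose inductively $R^k\in\mathcal C$, with increasing sets $V_{R^k}\ni x_k,y_k$, and $\lm_k\ge k$ such that $R=R^k$ satisfies
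\begin{equation}\label{tasks}
\begin{gathered}
\lm_lR_{\lm_l}(x_l,x_l)>1-\tfrac1l,\qquad b_R^{\lm_l}(x_l,y_l)<b(x_l,y_l)+\tfrac1l,\\
d_R^{\lm_l}(x_l)>\min\{d(x_l),l\}-\tfrac1l
\end{gathered}
\end{equation}
for all $l\le k$, and $\|R_1^k(x_l,\cdot)-R_1^{k-1}(x_l,\cdot)\|_1<2^{-k}$ for $l<k$. Then $R_1^k$ converges strongly on $\ell^1(V)$. By \eqref{series}, each $R^k_\lm$ converges strongly to some $R_\lm$. The resolvent equation, the bound $\lm R_\lm1\le1$ and honesty pass to the limit, and so does \eqref{tasks} with weak inequalities.

By the first inequality in \eqref{tasks}, each point mass $\delta_x$ lies in the closure of the common range of the $R_\lm$. Hence $\lm\delta_xR_\lm\to\delta_x$, and $R$ is a resolvent on $V$. For given vertices and large $k$ we have $b^\lm_{R^k}\ge b$ and $d^\lm_{R^k}\le d$. Therefore $b_R\ge b$ and $d_R\le d$. The reverse inequalities follow from \eqref{tasks} and \eqref{mono}.
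\end{proof}

We next recall the \emph{minimal chain} $X$. At $x\in S$ it waits for an exponential time of rate $d(x)$. It then jumps to $y\in V$ with probability $b(x,y)/d(x)$ or is killed with probability $c(x)/d(x)$. Its lifetime $\zeta$ is the first time at which it jumps into $I$, is killed, or has made infinitely many jumps. The way in which it ends is recorded by its \emph{exit}
$$\chi\in I\sqcup C\sqcup Z\sqcup\{\dagger\}.$$
If the chain jumps to $a\in I$, then $\chi=a$. If it is killed at $x$, then $\chi=x^\dagger$, where $C:=\{x^\dagger:c(x)>0\}$. If it explodes, then $\chi$ is the class of the sequence of visited vertices in $Z$. Here $Z$ is $S^\N$ modulo deletion of finitely many initial terms, with the quotient $\sigma$-algebra. If $\zeta=\infty$, then $\chi=\dagger$.

An \emph{exit space} $\partial$ is obtained by choosing pairwise disjoint, possibly empty, measurable sets $Z_a\subseteq Z$, $a\in I$, and identifying all of $Z_a$ with the point $a$. The set $Z_0:=Z\setminus\bigcup_aZ_a$ is its \emph{free part}. Once an exit space is chosen, $\chi$ takes values in $\partial$. All subsets of $\partial$ below are measurable.

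A \emph{path} is a triple $((X_t)_{0<t<\zeta},\zeta,\chi)$. Its law for the starting point $x$ is denoted by $\PP_x$. For $a\in I$ we let $\PP_a$ be the point mass at the path with $\zeta=0$ and $\chi=a$. Null sets in $\partial$ refer to the finite measure
$$\omega:=\sum_{x\in V}\eps_x\PP_x(\chi\in\cdot),$$
where $(\eps_x)$ is a fixed positive summable family. Each point of $I\cup C$ has positive measure. Moreover,
\begin{equation}\label{levy}
\sup_{x\in S}\EE_x[e^{-\zeta};\chi\in A]=1\qquad\text{for every non-null }A\subseteq Z_0 .
\end{equation}
Indeed, let $h(x)$ denote this expectation and let $\tau_k$ be the jump times. Martingale convergence gives $e^{-\tau_k}h(X_{\tau_k})\to e^{-\zeta}$ on $\{\chi\in A\}$.

We write $\theta[\,\cdot\,]$ for the integral with respect to a measure $\theta$.

\begin{definition}(Sources and entrance laws)
A \emph{source} is a measure $\theta$ on paths with the following properties:
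\begin{itemize}
\item $\theta[1-e^{-\zeta}]<\infty$, and $\chi\in I$ on $\{\zeta=0\}$.
\item For each $t>0$, on $\{t<\zeta\}$ and given $(X_s)_{s\le t}$, the rest of the path, including its exit, has law $\PP_{X_t}$.
\end{itemize}
A source $\eta$ is an \emph{entrance law} if $\eta(\zeta=0)=0$ and $\lim_{t\to0}\eta(X_t=y)=0$ for all $y$.
\end{definition}

The measure $\theta(\chi\in\cdot)$ of a source vanishes on null sets.

\smallskip

\textbf{Remark.} These objects have a well known analytic meaning \cite{Fel2,Chu}. The functions $x\mapsto\EE_x[e^{-\zeta}g(\chi)]$ with $g$ bounded and supported in $Z$ are the bounded solutions of $(\wl+1)u=0$ on $S$ which vanish on $I$. Entrance laws correspond, via $v(y)=\int_0^\infty e^{-t}\eta(X_t=y)\,dt$, to the non-negative solutions $v\in\ell^1(S)$ of
\begin{equation}\label{adjoint}
(1+d(y))v(y)=\sum_{x\in S}v(x)b(x,y),\qquad y\in S .
\end{equation}

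\section{Graphs associated to a semigroup}\label{Graphs}

In this section we formulate our conditions, state the main theorem and draw some elementary consequences of the conditions.

\medskip

Let a graph and an exit space be given. For $a\in I$ we define
$$\BB_a:=\sum_{y\in V}b(a,y)\PP_y,\qquad \nu_a:=\BB_a(\chi\in\cdot)+\infty\cdot\delta_a .$$
Thus, $\nu_a$ gives the rate at which the jumps from $a$ lead to the various exits. We say that a sequence of sets $A_k\subseteq\partial$ \emph{vanishes for} $I'\subseteq I$ if $\omega(A_k)\to0$ and $\nu_i(A_k)\to0$ for each $i\in I'$.

\begin{definition}(Global conditions)
\begin{itemize}
\item[$\cT$] $\BB_a[1-e^{-\zeta}]<\infty$ for all $a\in I$.
\item[$\cN$] Each $\nu_a$ is $\sigma$-finite on $\partial\setminus\{a\}$. For $a\ne i$ in $I$ there is $U\subseteq\partial$ with $\nu_a(\partial\setminus U)+\nu_i(U)<\infty$.
\item[$\cS$] There are $x_k\in V$ and a sequence $(A_k)$ vanishing for $I$ such that $\EE_{x_k}[e^{-\zeta};\chi\in A_k]\to1$.
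\end{itemize}
\end{definition}

\begin{definition}(Local conditions)
Assume $\cT$ and let $a\in I$.

\textup{(a)} A \emph{return law} at $a$ is a source $\theta=\BB_a+\eta$, where $\eta$ is a possibly trivial entrance law, such that $\theta$ has infinite mass and $\theta(\chi\ne a)<\infty$.

\textup{(b)} The vertex $a$ is \emph{approachable} if there is a sequence $(A_k)$ vanishing for $I\setminus\{a\}$ such that either all $A_k$ are non-null subsets of $Z_0$, or there are entrance laws $\eta_k$ of mass one with
\begin{equation}\label{approach}
\eta_k[e^{-\zeta};\chi\in A_k\cup\{a\}]\to1 .
\end{equation}

\textup{(c)} A \emph{barrier} at $a$ is a function $g\colon\partial\to[0,1]$ with $g(a)=1$ and $J:=\{g>0\}\setminus\{a\}\subseteq I$ such that
$$\nu_a[1-g]<\infty,\qquad \nu_a(J)=\infty,\qquad \nu_i(J\setminus\{i\})<\infty\ \text{ for all }i\in I\setminus\{a\},$$
and such that each $j\in J$ has a return law $\theta_j$ with
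\begin{equation}\label{barrier}
\theta_j[e^{-\zeta}g(\chi)-g(j)]\ge g(j).
\end{equation}

Condition $\cL$ holds if every $a\in I$ has a return law, is approachable, or has a barrier.
\end{definition}

A process has to leave an instantaneous vertex at an infinite rate, and almost always it has to come back quickly. With a return law it comes back through stable vertices. At an approachable vertex it can be sent back through points at infinity. With a barrier it comes back through other instantaneous vertices, at which \eqref{barrier} plays the role of $(\wl+1)g\le0$. Condition $\cS$ provides a way back which serves all vertices at once.

\begin{theorem}\label{main}(Characterization of realizable graphs)
Let $(b,d)$ be a graph over $V$. Then the following assertions are equivalent:
\begin{itemize}
\item[(i)] The graph is realized by a semigroup.
\item[(ii)] $\cT$ holds, and there is an exit space which satisfies $\cN$ and at least one of $\cS$ and $\cL$.
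\end{itemize}
The graph is realized by an honest semigroup if and only if the exit space in \textup{(ii)} can be chosen so that, in addition,
\begin{itemize}
\item[$(\mathcal H)$] $c\equiv0$, or $\cS$ holds, or $\omega(Z_0)>0$, or there is an entrance law of mass one.
\end{itemize}
\end{theorem}

\textbf{Remarks.} (a) If the minimal chain does not explode, there is only one exit space up to null sets, and it is countable. In general, $\cN$ forces $Z_a$ to contain the part of $Z$ on which $\BB_a(\chi\in\cdot)$ takes only the values $0$ and $\infty$. If $\cN$ and $\cS$ hold for some exit space, then, by taking preimages, they hold for this smallest choice of the $Z_a$. So other choices matter only for $\cL$.

(b) The theorem concerns existence. It does not list all realizations, and it does not decide whether a symmetric graph has a symmetric realization.

\medskip

The proof is given in the next three sections. We prepare it with two lemmas.

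\begin{lemma}\label{basic}
Assume $\cT$ and $\cN$.

\textup{(a)} For $a\in I$ there are sets $U_k\downarrow\{a\}$ such that $\nu_a(\partial\setminus U_k)<\infty$ for all $k$ and, for each $i\ne a$, $\nu_i(U_k)<\infty$ for large $k$.

\textup{(b)} Let $g\colon\partial\to[0,1]$ satisfy \eqref{barrier} for a return law at $j$. Then $g(j)<1$, and $(g-s)_+/(1-s)$ satisfies \eqref{barrier} whenever $0\le s<g(j)$.
\end{lemma}

\begin{proof}
(a) Intersect the sets $U$ which $\cN$ provides for the first $k$ vertices $i\ne a$. Then remove the $k$th member of an exhaustion of $\partial\setminus\{a\}$ by sets of finite $\nu_a$-measure.

(b) If $g(j)=1$, the integrand in \eqref{barrier} is non-positive, which is impossible. The second claim follows from $e^{-\zeta}(g(\chi)-s)_+-(g(j)-s)\ge e^{-\zeta}g(\chi)-g(j)$.
\end{proof}

\begin{lemma}\label{unsafe}
Assume that $\cN$ holds and $\cS$ fails. Then there are a finite set $I_*\subseteq I$ and $\delta>0$ such that $\sigma:=\omega+\sum_{i\in I_*}\nu_i$ has the following properties:

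\textup{(a)} If $\sigma(A)<\delta$, then $\EE_x[e^{-\zeta};\chi\in A]\le1-\delta$ for all $x\in V$.

\textup{(b)} $\sigma(\{i\})\ge\delta$ for all $i\in I$. Up to a null set, $Z_0$ is a countable disjoint union of atoms of $\omega$.

\textup{(c)} $\nu_i(I\setminus\{i\})<\infty$ for all $i\in I\setminus I_*$.
\end{lemma}

\begin{proof}
If (a) failed for all choices, an exhaustion of $I$ by finite sets together with $\delta=1/k$ would give $\cS$. By (a) and \eqref{levy}, every point of $I$ and every non-null subset of $Z_0$ has $\sigma$-measure at least $\delta$. As $Z_0$ is a countable union of sets of finite $\sigma$-measure, (b) follows. For $i\notin I_*$, Lemma~\ref{basic} gives $U$ with $\nu_i(\partial\setminus U)+\sigma(U)<\infty$. By (b), $U\cap I$ is finite. Each of its points other than $i$ has finite $\nu_i$-measure by $\cN$. This gives (c).
\end{proof}

\section{Necessity of the conditions}\label{Necessity}

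In this section we fix a realization of $(b,d)$ and extract the conditions from its sample paths. We use the process $Y$ on $E\supseteq V\cup\{\Delta\}$, its laws $\QQ_\xi$, the functions $u_a(\xi)=\QQ_\xi[e^{-T_a}]$ and the excursion measures $\nn_a$ of Appendix~\ref{Ray}.

\medskip

Start $Y$ in $V$ and stop it at the first time $\zeta$ at which it is outside $S$ or its jumps accumulate. By (A3) this gives the minimal chain, jumps into $E\setminus V$ counting as killing. For each bounded Borel function $\ph$ on $E$ there is a function $\widehat\ph$, independent of the starting point, with
$$\QQ_x\big[\ph(Y_\zeta)1_{\{\zeta<\infty\}}\,\big|\,X,\zeta,\chi\big]=\widehat\ph(\chi).$$
Indeed, $\widehat\ph=\ph$ on $I$ and $\widehat\ph(\dagger)=0$, and on $C$ the claim is the Markov property. On $Z$, martingale convergence shows that we may take the upper limit of $x\mapsto\QQ_x[\ph(Y_\zeta);\zeta<\infty]$ along the visited vertices. Statements about such functions are understood up to null sets.

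We let $Z_a:=Z\cap\{\widehat{1_{\{a\}}}=1\}$ and use the resulting exit space throughout this section. As $\widehat\ph=\ph(a)$ on $Z_a$, each $\widehat\ph$ is a function on $\partial$. For $a\in I$ put $g_a:=\widehat{u_a}$. By the strong Markov property, (A2), (A3) and the choice of $Z_a$,
\begin{equation}\label{ga}
u_a(x)=\EE_x[e^{-\zeta}g_a(\chi)]\quad(x\in V),\qquad \{g_a=1\}=\{a\}.
\end{equation}

\begin{prop}\label{TN}
Conditions $\cT$ and $\cN$ hold. Moreover, $\nu_a[1-g_a]<\infty$, and for $i\ne a$ we have $\nu_i(g_a>s)<\infty$ if $s<1$ is close to $1$.
\end{prop}

\begin{proof}
The Markov property of $\nn_a$ gives
\begin{equation}\label{exc}
\nn_a[1-u_a(Y_t);t<T_a]\le\nn_a[1-e^{-T_a}]<\infty\qquad(t>0).
\end{equation}
Let $t\to0$. By Fatou's lemma, (A4) and \eqref{ga},
$$\BB_a[1-e^{-\zeta}g_a(\chi)]=\sum_yb(a,y)(1-u_a(y))<\infty .$$
This yields $\cT$ and $\nu_a[1-g_a]<\infty$. In particular, $\nu_a$ is $\sigma$-finite off $a$.

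Stopping at the first visit to $\{a,i\}$ shows that $u_a+u_i\le1+\max\{u_a(i),u_i(a)\}<2$ on $E$. So $g_a+g_i\le2s$ for $s<1$ close to $1$. Then $1-g_i\ge1-s$ on $U:=\{g_a>s\}$ and $1-g_a\ge1-s$ off $U$. Hence $\nu_i(U)+\nu_a(\partial\setminus U)<\infty$.
\end{proof}

We now study how a path of $Y$ begins. For rational $t>0$ let $\zeta_t$ and $\chi_t$ be the lifetime and the exit of the minimal chain which starts at time $t$. If $Y_t=\Delta$, put $\zeta_t=0$ and $\chi_t=\dagger$. The function $t\mapsto t+\zeta_t$ is non-decreasing. Let $\rho$ be its limit as $t\to0$. The event $\{\rho=0\}$ is determined by the germ of $Y$ at time $0$. If $\rho>0$, then $t+\zeta_t=\rho$ and $\chi_t$ is constant for $t<\rho$. In this case $(Y_t)_{0<t<\rho}$ defines a path of lifetime $\rho$, which we call the \emph{initial piece}.

Under $\QQ_\xi$, or under $\nn_j$ with $j\in I$, the distribution $\eta$ of the initial piece on $\{\rho>0,\,Y_0\notin S\}$ is an entrance law. It is a source by the Markov property and, in the case of $\nn_j$, by $\rho\le T_j$. Furthermore, for $y\in S$ and $t\downarrow0$,
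$$\eta(X_t=y)\,e^{-d(y)(1-t)}=\eta(X\equiv y\text{ on }[t,1])\downarrow\eta(X\equiv y\text{ on }(0,1])=0 .$$

\begin{prop}\label{ideal}(Ideal points)
Assume that $\cS$ fails and let $\xi\in E\setminus(V\cup\{\Delta\})$. Then there is a non-null subset of $Z_0$ on which $g_a=u_a(\xi)$ for all $a\in I$, or there is an entrance law $\eta$ of mass one with $\eta[e^{-\zeta}g_a(\chi)]=u_a(\xi)$ for all $a\in I$.
\end{prop}

\begin{proof}
Take $I_*,\delta,\sigma$ from Lemma~\ref{unsafe}. Let $O_k$ be the ball of radius $1/k$ about $\xi$. The sets $A_k:=\{\widehat{1_{O_k}}>1-1/k\}$ decrease to $A_\infty:=\{\widehat{1_{\{\xi\}}}=1\}\subseteq C\cup Z_0$. If $A_\infty\cap Z_0$ is non-null, the first alternative holds. So assume that it is null.

For $i\in I_*$ and large $k$, the function $u_i$ is bounded away from $1$ on $O_k$ by (A2). Hence so is $g_i$ on $A_k$, and Proposition~\ref{TN} gives $\sigma(A_k)<\infty$. We can therefore fix $k$ and a finite set $C_0\subseteq C$ such that $A:=A_k\setminus C_0$ satisfies $\sigma(A)<\delta$.

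Suppose that $\rho=0$ holds $\QQ_\xi$-almost surely. As $t\to0$, we then have $\zeta_t\to0$, and $Y$ tends to $\xi$ uniformly on $[t,t+\zeta_t]$. Thus, with probability tending to one, $Y_t\in V$, $\chi_t\notin C_0$ and $Y_{t+\zeta_t}\in O_k$. The last property implies $\widehat{1_{O_k}}(\chi_t)\to1$ in probability. It follows that $\QQ_\xi[e^{-\zeta_t};\chi_t\in A,\,Y_t\in V]\to1$. By the Markov property at $t$, this contradicts Lemma~\ref{unsafe}(a).

By Blumenthal's zero-one law, $\rho>0$ almost surely. The law $\eta$ of the initial piece is an entrance law of mass one. As $T_a\ge\rho$, we get $\QQ_\xi[e^{-T_a};\rho>t]=\eta[e^{-\zeta}g_a(\chi);\zeta>t]$ from \eqref{ga}. Now let $t\to0$.
\end{proof}

\begin{prop}\label{return}(Excursions)
Let $j\in I$ and assume that $g_j\le s<1$ on $\partial\setminus\{j\}$. Then $j$ has a return law $\theta_j$ with the following property: if $a\in I\setminus\{j\}$ and $u_a\le u_a(j)$ on $E\setminus V$, then $g_a$ satisfies \eqref{barrier}.
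\end{prop}

\begin{proof}
By \eqref{ga}, $(1-s)\PP_x(\chi\ne j)\le1-u_j(x)$. So, for each event $\Gamma$ determined by the germ of $Y$ at $0$,
\begin{equation}\label{germ}
(1-s)\,\nn_j(\Gamma,\,t<T_j,\,\chi_t\ne j)\le\nn_j[1-u_j(Y_t);\Gamma,\,t<T_j].
\end{equation}
On $\{\rho=0\}$ we have $t+\zeta_t<T_j$, and hence $\chi_t\ne j$, for small $t$. First let $\Gamma$ be the whole space. By \eqref{exc} and Fatou's lemma, $\nn_j(\rho=0)<\infty$, and the initial pieces with exit other than $j$ have finite mass. Next let $\Gamma=\{\rho=0,\,Y_0=j\}$. The right side of \eqref{germ} tends to zero by dominated convergence, so this event is null. Together with (A4), this shows that $\{\rho=0\}$ consists, up to a null set, of the event $\{Y_0\in I\setminus\{j\}\}$ and the event $\Gamma_0:=\{\rho=0,\,Y_0\notin V\}$.

Let $\theta_j$ be the distribution of the initial piece on $\{\rho>0\}$ plus $\sum_{i\in I}b(j,i)\PP_i$. By (A4), it is the sum of $\BB_j$ and an entrance law. We have seen that $\theta_j(\chi\ne j)<\infty$. The mass of $\theta_j$ is infinite, because $\nn_j$ has mass $d(j)=\infty$ and $\nn_j(\Gamma_0)<\infty$. So $\theta_j$ is a return law.

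Let $T:=T_a\wedge T_j$ and $\Psi:=e^{-T}u_a(Y_T)-u_a(j)$. By (A5), $\nn_j[\Psi]=u_a(j)$. The Markov property at $t$ and \eqref{ga} give
$$\nn_j[\Psi;\rho>t]=\theta_j[e^{-\zeta}g_a(\chi)-g_a(j);\zeta>t].$$
Similarly, $\nn_j[\Psi;\rho=0]=\nn_j[e^{-(t\wedge T)}u_a(Y_{t\wedge T})-u_a(j);\rho=0]$. We let $t\to0$ in both identities and add them. This yields
$$g_a(j)=u_a(j)=\theta_j[e^{-\zeta}g_a(\chi)-g_a(j)]+\nn_j[u_a(Y_0)-u_a(j);\Gamma_0].$$
The last term is non-positive by assumption.
\end{proof}

\begin{proof}[Proof of necessity in Theorem~\ref{main}]
By Proposition~\ref{TN} we may assume that $\cS$ fails. We use the notation of Lemma~\ref{unsafe}. Let $a\in I$ be a vertex which is not approachable.

By \eqref{ga} and Proposition~\ref{TN}, the sequence $A_k:=\{g_a>1-1/k\}\setminus\{a\}$ vanishes for $I\setminus\{a\}$. Moreover,
$$1-e^{-\zeta}1_{A_k\cup\{a\}}(\chi)\le k\,(1-e^{-\zeta}g_a(\chi)).$$
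As $a$ is not approachable, there is therefore $s<1$ such that $g_a\le s$ on $Z_0$ and $\eta[e^{-\zeta}g_a(\chi)]\le s$ for all entrance laws $\eta$ of mass one. Proposition~\ref{ideal} gives $u_a\le s$ on $E\setminus V$, and then (A3) gives $g_a\le s$ on $C$. Increasing $s$, we may assume that $\nu_i(g_a>s)<\infty$ for $i\in I_*\setminus\{a\}$. Thus
$$J:=\{g_a>s\}\setminus\{a\}\subseteq I\setminus I_* .$$

If $J$ is finite, then $g_a$ is bounded away from $1$ off $a$, and $a$ has a return law by Proposition~\ref{return}.

Let $J$ be infinite. Then $\sigma(J)=\infty$, which forces $\nu_a(J)=\infty$. For $i\ne a$ we have $\nu_i(J\setminus\{i\})<\infty$, by the choice of $s$ or by Lemma~\ref{unsafe}(c). Let $j\in J$. From $u_a\ge u_a(j)u_j$ we get $g_a\ge u_a(j)g_j$. So for $s'$ close to $1$ the set $\{g_j>s'\}$ lies in $J\cup\{a\}$. As $j\notin I_*$, it also has finite $\sigma$-measure, and hence it is finite. Thus $g_j$ is bounded away from $1$ off $j$. By Proposition~\ref{return}, $g_a$ satisfies \eqref{barrier} at $j$. Now Lemma~\ref{basic}(b) and $\nu_a[1-g_a]<\infty$ show that $(g_a-s)_+/(1-s)$ is a barrier at $a$. This proves $\cL$.

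Finally, let the realization be honest and $c(x)>0$ for some $x$. By (A3), $Y$ jumps from $x$ into $E\setminus(V\cup\{\Delta\})$ with positive probability. So this set is non-empty, and Proposition~\ref{ideal} gives $(\mathcal H)$.
\end{proof}

\section{Boundary conditions of finite rank}\label{Finite}

In this section we construct realizations as limits of resolvents given by finitely many boundary conditions. To treat barriers later on, we have to start from processes slightly more general than the minimal chain.

\medskip

Let $S\subseteq W\subseteq V$. For $x\in V$ put
$$\beta_x:=\sum_{a\in V\setminus W}b(x,a)\delta_a+c(x)\delta_{x^\dagger},$$
where the last term is present only if $x\in S$ and $c(x)>0$.

\begin{definition}
A \emph{partial realization} on $W$ consists of a measurable space $\partial\supseteq(V\setminus W)\sqcup C$ and probability measures $\PP_x$, $x\in V$, on paths in $W$ with exits in $\partial$, which have the Markov property at fixed times and satisfy the following conditions:
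\begin{itemize}
\item For $a\notin W$ we have $\zeta=0$ and $\chi=a$ under $\PP_a$.
\item $\Phi_\lm(x,y):=\int_0^\infty e^{-\lm t}\PP_x(X_t=y)\,dt$ is a resolvent on $W$ with $b_\Phi=b$ and $d_\Phi=d$ on $W$.
\item For $x\in W$ the measure $\beta_x$ is finite, and $\lim_{\lm\to\infty}\lm\EE_x[e^{-\lm\zeta};\chi\in A]=\beta_x(A)$ for all $A\subseteq\partial$.
\end{itemize}
\end{definition}

A decomposition at the first jump shows that the minimal chain is a partial realization on $S$. The measures $\omega$ and $\BB_a$, sources, entrance laws and return laws are defined for partial realizations exactly as before. If a source has the form $\theta=\sum_xw(x)\PP_x+\eta$ with an entrance law $\eta$, then, as $\lm\to\infty$,
\begin{equation}\label{asym}
\begin{gathered}
\theta[1-e^{-\lm\zeta}]=o(\lm),\qquad \theta[1-e^{-\lm\zeta}]\uparrow\theta(\zeta>0),\\
\lm\int_0^\infty e^{-\lm t}\theta(X_t=y)\,dt\to w(y)\qquad(y\in W).
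\end{gathered}
\end{equation}
The first line follows from dominated and monotone convergence. In the second, $\eta$ contributes zero by definition. The sum over $x$ is treated by dominated convergence, using $\lm\Phi_\lm(x,y)\Phi_1(y,y)\le\lm(\Phi_\lm\Phi_1)(x,y)\le2\Phi_1(x,y)$ for $\lm\ge2$.

\begin{theorem}\label{glue}
Let a partial realization on $W$ be given. Let $V\setminus W=I_0\sqcup I_1$, let $F$ be a countable set, and put $K:=I_0\sqcup I_1\sqcup F$. For $n\in K$ let $\theta_n$ be a source and $\mu_n:=\theta_n(\chi\in\cdot)$, with $\infty\cdot\delta_n$ added if $n\in V$. Assume the following:
\begin{itemize}
\item[(G1)] For $a\in I_0$, $\theta_a$ is a return law at $a$. For $a\in I_1$, $\theta_a=\BB_a$. For $f\in F$, $\theta_f=\sum_k\PP_{y_k}$ with infinitely many distinct $y_k\in W$.
\item[(G2)] For $a\in I_0\cup I_1$ there are sets $U_k\downarrow\{a\}$, equal to $\{a\}$ if $a\in I_0$, such that $\mu_a(\partial\setminus U_k)<\infty$ and, for each $n\in K\setminus\{a\}$, $\mu_n(U_k)<\infty$ for large $k$.
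\item[(G3)] For $a\in I_1$ there are sets $A_k$ with $\omega(A_k)\to0$ and $\mu_n(A_k)\to0$ for $n\in K\setminus\{a\}$ such that one of the following holds:
\begin{itemize}
\item[$(\alpha)$] There are entrance laws $\eta_k$ of mass one satisfying \eqref{approach}.
\item[$(\beta)$] There are distinct $f_k\in F\cup I_1$ with $\mu_{f_k}(\partial\setminus A_k)+\mu_a(A_k)<\infty$.
\end{itemize}
\end{itemize}
Then $(b,d)$ has a realization. It has an honest one if, in addition, $I_1\cup F\ne\emptyset$ or there is an entrance law of mass one.
\end{theorem}

The proof needs two lemmas. The assumptions of the theorem are in force for the rest of the section.

A \emph{node} is an element of $K$ or an \emph{entrance node}. The latter is a new symbol $n$ together with an entrance law $\theta_n$ of mass one, and we again put $\mu_n:=\theta_n(\chi\in\cdot)$. A \emph{system} $\sys=(N,\pi,r)$ consists of a finite set $N$ of nodes, a measurable map $\pi\colon\partial\to N\cup\{\Delta\}$ and rates $r\colon N\times(N\cup\{\Delta\})\to[0,\infty)$ such that
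\begin{itemize}
\item $\mu_n(\pi\ne n)<\infty$ and $r(n,n)=0$ for all $n\in N$,
\item $r(n,\cdot)=0$ if $n$ is an entrance node,
\item $\pi^{-1}(a)=\{a\}$ and $r(\cdot,a)=0$ for all $a\in N\cap I_0$.
\end{itemize}
The first condition implies $\pi(a)=a$ for $a\in N\cap V$. Informally, a path with exit $\chi$ is continued from the node $\pi\chi$, the node $n$ emits paths according to $\theta_n$, and $r$ adds jumps between nodes. No time is spent at nodes outside $V$.

Put $V_\sys:=W\cup(N\cap V)$. Let $m_n:=1$ for $n\in N\cap V$ and $m_n:=0$ for the other nodes. For bounded $\ph$ on $V_\sys$ and $\psi\in\R^N$, extended by $\psi(\Delta)=0$, define
\begin{align*}
H_\lm\psi(x)&:=\EE_x[e^{-\lm\zeta}\psi(\pi\chi)],\qquad x\in V_\sys,\\
G_\lm\ph(n)&:=m_n\ph(n)+\theta_n\Big[\int_0^\zeta e^{-\lm t}\ph(X_t)\,dt\Big],\\
M_\lm\psi(n)&:=\lm m_n\psi(n)+\theta_n[\psi(n)-e^{-\lm\zeta}\psi(\pi\chi)]+\sum_{n'}r(n,n')(\psi(n)-\psi(n')).
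\end{align*}
The matrix $M_\lm$ has finite entries, which are non-positive off the diagonal, and $M_\lm1\ge\lm G_\lm1>0$. So it has a non-negative inverse, and $\lm M_\lm^{-1}G_\lm1\le1$. We extend $\Phi_\lm$ by zero to $V_\sys$ and set
\begin{equation}\label{feller}
R^\sys_\lm:=\Phi_\lm+H_\lm M_\lm^{-1}G_\lm .
\end{equation}

\begin{lemma}\label{rates}
$R=R^\sys$ is a resolvent on $V_\sys$. It is honest if $\Delta$ is unused, that is, if $\pi^{-1}(\Delta)=\emptyset$ and $r(\cdot,\Delta)=0$. For $x\ne y$ in $V_\sys$ we have, with $r(x,\cdot):=0$ for $x\in W$,
$$b_R(x,y)=\begin{cases}b(x,y),&y\in W,\\ \beta_x(\pi^{-1}(y))+r(x,y),&y\in N.\end{cases}$$
Moreover, $d_R=d$ on $W$, and $d_R(a)\ge\theta_a(\zeta>0)+\sum_nr(a,n)$ for $a\in N\cap V$.
\end{lemma}

\begin{proof}
The Markov property gives
\begin{gather*}
H_\lm-H_\alpha=(\alpha-\lm)\Phi_\lm H_\alpha,\qquad G_\lm-G_\alpha=(\alpha-\lm)G_\lm\Phi_\alpha,\\
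M_\alpha-M_\lm=(\alpha-\lm)G_\lm H_\alpha .
\end{gather*}
Multiplying out $(\alpha-\lm)R_\lm R_\alpha$ now yields $R_\lm-R_\alpha$. Also $\lm R_\lm1\le\lm\Phi_\lm1+H_\lm1\le1$, with equalities if $\Delta$ is unused.

Write $M_\lm=D-B$, where $D$ is the diagonal part, and let $\lm\to\infty$. The matrix $B$ stays bounded. By \eqref{asym} and dominated convergence:
\begin{itemize}
\item For $a\in N\cap V$ we have $D(a)\sim\lm$, and $B(a,n)\to\beta_a(\pi^{-1}(n))+r(a,n)$ for $n\neq a$.
\item For $n\in F$ we have $D(n)\to\infty$.
\item For entrance nodes we have $D(n)\to1$ and $B(n,\cdot)\to0$.
\end{itemize}
In particular, $D^{-1}B\to0$. Fix $y\in V_\sys$ and let $\psi:=M_\lm^{-1}G_\lm1_{\{y\}}$, so that
\begin{equation}\label{psi}
\psi=D^{-1}G_\lm1_{\{y\}}+D^{-1}B\psi .
\end{equation}
Then $R_\lm(a,y)=\psi(a)$ for $a\in N\cap V$. For $x\in W$ we have $R_\lm(x,y)=\Phi_\lm(x,y)+H_\lm\psi(x)$ and $\lm H_\lm(x,n)\to\beta_x(\pi^{-1}(n))$.

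Let $y\in W$. By \eqref{asym}, $\lm G_\lm1_{\{y\}}(n)$ tends to $b(n,y)$ for $n\in V$, is bounded for $n\in F$, and tends to zero for entrance nodes. So \eqref{psi} gives $\psi=o(1/\lm)$. Inserting this into \eqref{psi} again, we get $\lm^2\psi(a)\to b(a,y)$ for $a\in N\cap V$. Furthermore, $H_\lm\psi(x)=o(\lm^{-2})$ for $x\in W$.

Let $y\in N$. Then $G_\lm1_{\{y\}}=1_{\{y\}}$, so \eqref{psi} gives $\lm\psi\to1_{\{y\}}$. Inserting this into \eqref{psi} and into $H_\lm\psi$ yields the formula for $b_R(x,y)$, as well as $1/\psi(y)=D(y)+o(1)$. Finally, $D(y)-\lm\ge\theta_y[1-e^{-\lm\zeta}]+\sum_nr(y,n)$. These relations also show $\lm R_\lm(y,y)\to1$ in both cases.
\end{proof}

The next lemma shows that a new node has little effect if it quickly passes the process on to the place where it would have gone anyway. We take $\lm=1$ and drop this index.

\begin{lemma}\label{insert}
Let $\sys=(N,\pi,r)$ be a system and $o\in N\cup\{\Delta\}$. Let $\sys_k=(N\sqcup\{f_k\},\pi_k,r_k)$ be systems with matrices $M^k$. Let $p_k$ send $f_k$ to $o$ and fix $N\cup\{\Delta\}$. Put $\eps_k:=1-|M^k(f_k,o)|/M^k(f_k,f_k)$, where $|M^k(f_k,\Delta)|$ stands for $r_k(f_k,\Delta)$. Assume the following:
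\begin{itemize}
\item[(a)] $(\omega+\sum_{n\in N}\mu_n)(p_k\pi_k\ne\pi)\to0$.
\item[(b)] For $n\in N$, the image of the measure $r_k(n,\cdot)$ under $p_k$ agrees with $r(n,\cdot)$ off $n$.
\item[(c)] $\eps_k\big(1+\sum_{n\in N}|M^k(n,f_k)|\big)\to0$.
\end{itemize}
Then $R^{\sys_k}\to R^\sys$.
\end{lemma}

\begin{proof}
Let $|\ph|\le1$ on $V$ and $\psi:=(M^k)^{-1}G^k\ph$. Then $|\psi|\le1$. We have
$$G^k1(f_k)+\sum_{n\in N\cup\{\Delta\}}|M^k(f_k,n)|\le M^k(f_k,f_k).$$
So the equation $M^k\psi=G^k\ph$ at $f_k$ gives $|\psi(f_k)-\psi(o)|\le2\eps_k$. In the equation at $n\in N$ we first replace $\psi(f_k)$ by $\psi(o)$, and then $p_k\pi_k$ by $\pi$. By (b) this gives
$$|M(\psi|_N)(n)-G\ph(n)|\le2\eps_k|M^k(n,f_k)|+2\mu_n(p_k\pi_k\ne\pi).$$
In the same way, $|H^k\psi(x)-H(\psi|_N)(x)|\le2\eps_k+2\PP_x(p_k\pi_k\chi\ne\pi\chi)$ for $x\in V_\sys$. By (a) and (c), $R_1^{\sys_k}\ph(x)\to R_1^\sys\ph(x)$ uniformly in $\ph$. This is convergence of the rows in $\ell^1$.
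\end{proof}

\begin{proof}[Proof of Theorem~\ref{glue}]
Let $\mathcal C$ be the class of all $R^\sys$. It is non-empty, since we may take $N=\emptyset$ and $\pi\equiv\Delta$. For the statement on honesty we admit only systems in which $\Delta$ is unused. One such system is $N=\{n\}$, $\pi\equiv n$, $r=0$, where $n\in I_1\cup F$ or $n$ is an entrance node. The two steps below leave $\Delta$ unused if it was unused before.

By Lemma~\ref{rates}, $b_R\ge b$ and $d_R\le d$ for $R\in\mathcal C$. Moreover, $b_R(\cdot,y)=b(\cdot,y)$ and $d_R(y)=d(y)$ for all $y\in V_R\setminus I_1$. Here we use that a return law satisfies $\theta(\zeta>0)=\infty$. We now verify the density assumptions of Lemma~\ref{baire}. Let $\sys=(N,\pi,r)$ be a system. In both steps, $\pi_k$ and $r_k$ agree with $\pi$ and $r$, and new rates are zero, unless stated otherwise.

\smallskip

\textit{Step 1: Adding a vertex.} Let $a\in V\setminus V_\sys$ and $o:=\pi(a)$. Note that $o\notin I_0$. Take $U_k$ from (G2), put $f_k:=a$, and let $\pi_k:=a$ on $U_k$. For large $k$ and any value of $r_k(a,o)$ this defines a system. We have $\{p_k\pi_k\ne\pi\}\subseteq U_k\setminus\{a\}\downarrow\emptyset$, so (a) of Lemma~\ref{insert} holds, and (b) is clear. The entries $M^k(n,a)$, $n\in N$, do not depend on $r_k(a,o)$, while $\eps_k\to0$ as $r_k(a,o)\to\infty$ for fixed $k$. So (c) holds if $r_k(a,o)$ is large enough. Hence, for any $x,y\in V$, the resolvents with $x,y\in V_R$ are dense in $\mathcal C$.

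\smallskip

\textit{Step 2: Correcting an entry.} Let $a\in N\cap I_1$, $x\in V_\sys$ and $\eps>0$. Put $o:=a$ and take $A_k$ from (G3). In case $(\alpha)$ let $f_k$ be an entrance node with source $\eta_k$, and put $\pi_k:=a$ on $A_k$. In case $(\beta)$ take $f_k$ from (G3), and put $\pi_k:=f_k$ on $A_k$.

If $x\ne a$, then $\beta_x(\pi^{-1}(a))<\infty$. Choose a finite set $\Lambda\subseteq\pi^{-1}(a)\setminus\{a\}$ of atoms of $\beta_x$ with
$$\beta_x\big(\pi^{-1}(a)\setminus(\Lambda\cup\{a\})\big)<\eps/2 ,$$
and put $\pi_k:=f_k$ on $\Lambda$. If $x$ is a node, also put $r_k(x,f_k):=r(x,a)$ and $r_k(x,a):=0$. If $x=a$, put instead $\Lambda:=\emptyset$ and $r_k(a,f_k):=1/\eps$.

For large $k$ we have $f_k\notin N$, and $A_k$ misses $\Lambda$ and $N\cap V$ because $\omega(A_k)\to0$. We also have $\mu_n(\Lambda)<\infty$ for all $n\in N$. For $n=a$ this follows from (G2), and for $n\ne a$ from $\Lambda\subseteq\{\pi\ne n\}$. With (G3), it follows that $\sys_k$ is a system for large $k$.

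We check the assumptions of Lemma~\ref{insert}. The set $\{p_k\pi_k\ne\pi\}$ equals $A_k\setminus\pi^{-1}(a)$. Its $\mu_n$-measure tends to zero by (G3) if $n\in K\setminus\{a\}$. For $n=a$ and for entrance nodes it does so because $\mu_n$ is finite off $\pi^{-1}(a)$ and absolutely continuous with respect to $\omega$. This gives (a), and (b) holds by construction. In case $(\alpha)$ the entries $M^k(n,f_k)$ are bounded in $k$, $M^k(f_k,f_k)\le1$, and $|M^k(f_k,a)|\to1$ by \eqref{approach}. This gives (c). In case $(\beta)$ we obtain (c) by choosing $r_k(f_k,a)$ large, as in Step~1.

Thus $R^k:=R^{\sys_k}\to R^\sys$. By Lemma~\ref{rates}, $d_{R^k}(a)\ge1/\eps$ if $x=a$, and
$$b_{R^k}(x,a)\le b(x,a)+\eps/2+\beta_x(A_k)\qquad\text{if }x\ne a.$$
Here $\beta_x(A_k)\to0$, since $\beta_x\le\mu_x$ if $x$ is a node, while $\beta_x$ is finite and absolutely continuous with respect to $\omega$ if $x\in W$. So Lemma~\ref{baire} applies.
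\end{proof}

\section{Sufficiency of the conditions}\label{Sufficiency}

In this section we derive the assumptions of Theorem~\ref{glue} from those of Theorem~\ref{main}. Under $\cS$ this can be done for the minimal chain. Under $\cL$ we first have to include the supports of the barriers in the state space.

\medskip

Let a partial realization on $W$ be given, together with a set $J\subseteq V\setminus W$ and return laws $\theta_j$, $j\in J$. We define a \emph{passage} from $j$ by It\^o's synthesis of excursions \cite{Ito}, \cite[Chapter VI]{RW2}. Take a Poisson point process of pairs $(s,\text{path})$ with intensity $ds\otimes\theta_j$. Regard $s$ as the time spent at $j$, insert each path at its time $s$, and stop at the end of the first path with $\chi\ne j$. This makes sense because
$$\gamma_\lm:=\lm+\theta_j[1-e^{-\lm\zeta}1_{\{\chi=j\}}]<\infty .$$
By the exponential formula, the expected $\lm$-discounted times which a passage spends at $j$ and at $y\in W$ are
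\begin{equation}\label{pass1}
\gamma_\lm^{-1}\qquad\text{and}\qquad\gamma_\lm^{-1}\int_0^\infty e^{-\lm t}\theta_j(X_t=y)\,dt .
\end{equation}
Its duration $\tau$ and its exit $\chi'$ satisfy
\begin{equation}\label{pass2}
\EE[e^{-\lm\tau};\chi'\in A]=\gamma_\lm^{-1}\theta_j[e^{-\lm\zeta};\chi\in A\setminus\{j\}].
\end{equation}

Define $\PP'_x$ as follows. Begin with a path of law $\PP_x$ if $x\notin J$, and with a passage if $x\in J$. Whenever the exit is a point $j\in J$, continue with an independent passage from $j$. If infinitely many passages, from $j_1,j_2,\dots$, are completed in finite time, stop and assign the exit $\kappa(j_1,j_2,\dots)$. Here $\kappa$ is a given measurable shift invariant map whose values lie in $\partial\setminus J$ or in a one-point set added to it. In the same way, any source $\theta$ is continued to a measure $\theta'$.

\begin{lemma}\label{enlarge}
The measures $\PP'_x$ form a partial realization on $W\cup J$. If $\theta$ is a source with $\theta(\chi\in J)<\infty$, then $\theta'$ is a source, and it is an entrance law if $\theta$ is one.
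\end{lemma}

\begin{proof}
At a fixed time before its end, the process is either at some $j\in J$ or inside an inserted path at some $y\in W$. In the first case the unused part of the Poisson process is independent of the past. In the second case, by the compensation formula, the rest of the inserted path has law $\PP_y$ and is followed by an independent continuation. This is the Markov property.

Let $x\in W\cup J$. Let $\Phi^0_\lm(x,\cdot)$ and $h_\lm(x,\cdot)$ be the discounted occupation measure and the discounted exit distribution of the first path or passage. By assumption, or by \eqref{pass2} and $\gamma_\lm\sim\lm$, the measures $\lm h_\lm(x,\cdot)$ converge setwise to the finite measure $\beta_x$ belonging to $W$. On the countable set $J$ the convergence then holds in $\ell^1$. We have
\begin{align*}
\Phi'_\lm(x,y)&=\Phi^0_\lm(x,y)+\sum_{j\in J}h_\lm(x,\{j\})\Phi'_\lm(j,y),\\
\EE'_x[e^{-\lm\zeta};\chi\in A]&=h_\lm(x,A)+\sum_{j\in J}h_\lm(x,\{j\})\EE'_j[e^{-\lm\zeta};\chi\in A].
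\end{align*}
With \eqref{pass1}, these identities first give $\lm\Phi'_\lm(j,y)\to1_{\{j\}}(y)$ and $\EE'_j[e^{-\lm\zeta}]\to0$. Hence the first sum equals $\lm^{-2}(b(x,y)1_J(y)+o(1))$, and the second is $o(1/\lm)$. By \eqref{pass1} and \eqref{asym}, $\lm^2\Phi^0_\lm(j,y)\to b(j,y)$ for $y\in W$, and $\gamma_\lm-\lm\to\infty$. This gives all the required limits.

The statements on $\theta'$ follow from $\theta'[1-e^{-\zeta}]\le\theta[1-e^{-\zeta}]+\theta(\chi\in J)$ and $\theta'(X_t=y)\le\theta(X_t=y)+\theta(\zeta\le t,\,\chi\in J)$.
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem~\ref{main}]
Assume (ii). We distinguish two cases.

\smallskip

\textit{Case 1: $\cS$ holds.} We apply Theorem~\ref{glue} to the minimal chain, with $I_0=\emptyset$ and $I_1=I$. Then $\mu_a=\nu_a$. Take $x_k$ and $A_k$ from $\cS$. As $\omega(A_k)\to0$, each vertex occurs only finitely often among the $x_k$. So we may assume that the $x_k$ are distinct and lie either all in $I$ or all in $S$.

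Suppose they lie in $I$. Then $x_k\in A_k$ for large $k$, so the sequence $(\{x_k\})$ vanishes for $I$. Let $F=\emptyset$. Lemma~\ref{basic}(a) gives (G2). It also gives sets $A'_k\ni x_k$ with $\nu_{x_k}(\partial\setminus A'_k)<\infty$ such that $A'_k\setminus\{x_k\}$ has measure at most $1/k$ for $\omega$ and for the first $k$ of the measures $\nu_i$, $i\ne x_k$. The sequence $(A'_k)$ vanishes for $I$. So, after omitting finitely many terms, (G3)$(\beta)$ holds for each $a$ with $f_k=x_k$.

Suppose they lie in $S$. Passing to a subsequence, we may assume that
\begin{gather*}
\sum_k\big(1-\EE_{x_k}[e^{-\zeta};\chi\in A_k]\big)<\infty,\qquad\sum_{l>k}\PP_{x_k}(\chi\in A_l)\le2^{-k},\\
\sum_{k\ge k(a)}\nu_a(A_k)<\infty\quad\text{for each $a\in I$ and some $k(a)$}.
\end{gather*}
Replacing $A_k$ by $A_k\setminus\bigcup_{l>k}A_l$ preserves these properties and makes the sets disjoint. Let $F$ be a partition of $\N$ into infinitely many infinite sets. For $f\in F$ put
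$$\theta_f:=\sum_{k\in f}\PP_{x_k},\qquad A^f:=\bigcup_{k\in f}A_k .$$
Then $\theta_f$ is a source and $\mu_f(\partial\setminus A^f)<\infty$. The sets $A^f$ are disjoint. So, as $f$ runs through $F$, their measure tends to zero for $\omega$, for each $\mu_{f'}$ and for each $\nu_a$. This gives (G3)$(\beta)$. We obtain (G2) by removing $\bigcup_{k\ge k(a)}A_k$ from the sets of Lemma~\ref{basic}(a).

In both situations $I_1\cup F\ne\emptyset$, so there is an honest realization.

\smallskip

\textit{Case 2: $\cS$ fails and $\cL$ holds.} Take $I_*,\delta,\sigma$ from Lemma~\ref{unsafe}. Let $I_b$ be the set of vertices which have a barrier. By Lemma~\ref{unsafe}(c), $I_b\subseteq I_*$. For $a\in I_b$ choose a barrier $g_a$, and let $J_a:=\{g_a>0\}\setminus\{a\}$. For $a\ne a'$ the set $(J_a\cap J_{a'})\setminus I_*$ has finite $\sigma$-measure, so it is finite. By Lemma~\ref{basic}(b), $g_a<1$ on $J_a$, and $(g_a-s)_+/(1-s)$ is again a barrier, as $\nu_a(g_a\le s)<\infty$. Taking $s$ close to $1$, we may assume that the sets $J_a$ are disjoint from each other and from $I_*$. Their union $J$ satisfies
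\begin{equation}\label{nuJ}
\nu_i(J)<\infty\qquad\text{for all }i\in I\setminus(J\cup I_b).
\end{equation}

Apply Lemma~\ref{enlarge} to the minimal chain, the set $J$ and the return laws from \eqref{barrier}. Let $\kappa=a$ on the sequences which eventually stay in $J_a$, and let $\kappa$ be a fixed element of $I_b$ on all other sequences. We get a partial realization on $S\cup J$ with exits in $\partial\setminus J$, and its null sets are those of $\omega$.

Let $a\in I_b$. By \eqref{pass2}, inequality \eqref{barrier} says that a passage from $j\in J_a$ satisfies $\EE[e^{-\tau}g_a(\chi')]\ge g_a(j)$. Let $\tau_n$ be the time at which the $n$th passage ends and $j_n$ its exit. Then $e^{-\tau_n}g_a(j_n)$, stopped when $j_n\notin J_a$, is a bounded submartingale. By the choice of $\kappa$, its limit is at most $e^{-\zeta}1_{\{\chi=a\}}$. Therefore $\EE'_j[e^{-\zeta};\chi=a]\ge g_a(j)$, and so
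$$\BB'_a[1-e^{-\zeta}1_{\{\chi=a\}}]\le\BB_a[1-e^{-\zeta}g_a(\chi)]<\infty .$$
As $\BB'_a$ has infinite mass, it is a return law at $a$ for the new partial realization.

We now choose the data of Theorem~\ref{glue}. Let $I_1$ be the set of approachable vertices in $I\setminus(J\cup I_b)$, and let $I_0:=I\setminus(J\cup I_1)$. For $a\in I_1\cup I_b$ we use the source $\BB'_a$. Each $a\in I_0\setminus I_b$ has a return law by $\cL$, and we use its continuation. Let $F$ be the family of atoms of $Z_0$. For $f\in F$, \eqref{levy} gives distinct $y_k\in S$ with $\sum_k(1-\EE_{y_k}[e^{-\zeta};\chi\in f])<\infty$, and we use the source $\sum_k\PP'_{y_k}$. By Lemma~\ref{enlarge} and \eqref{nuJ}, (G1) holds. We note two properties of the measures $\mu_n$:
\begin{itemize}
\item[(1)] For $i\in I_1$, \eqref{nuJ} shows that $\mu_i$ is the sum of $\nu_i|_{\partial\setminus J}$ and a finite measure which is absolutely continuous with respect to $\omega$.
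\item[(2)] For $n\in I_0\cup F$, the measure $\mu_n$ is finite outside the atom $n$. Hence $\omega(A_k)\to0$ implies $\mu_n(A_k)\to0$.
\end{itemize}
Condition (G2) follows from (1), (2) and Lemma~\ref{basic}(a).

To check (G3), let $a\in I_1$ and take $(A_k)$ from the definition of approachability. By \eqref{nuJ}, $\nu_a(A_k\cap J)\to0$. So $\sigma(A_k\cap J)\to0$, and $A_k\cap J=\emptyset$ for large $k$ by Lemma~\ref{unsafe}(b). By (1) and (2), $\mu_n(A_k)\to0$ for $n\ne a$. If \eqref{approach} holds, then it also holds for the continuations $\eta'_k$, which gives $(\alpha)$. Otherwise we replace $A_k$ by an atom $f_k\in F$ which it contains up to a null set. Along a subsequence these atoms are distinct, and $\mu_a(f_k)<\infty$ by $\cN$ and (1). This gives $(\beta)$.

So Theorem~\ref{glue} yields a realization. It yields an honest one if $\omega(Z_0)>0$ or if there is an entrance law of mass one.

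It remains to find an honest realization when neither of these holds and $c\equiv0$. Then $I_1=\emptyset$. Apply Lemma~\ref{enlarge} once more, now to the set $I_0$, with $\kappa$ equal to a new point. We get a partial realization on $V$ with $\beta_x=0$ for all $x$. Thus $h_\lm(x):=\EE_x[e^{-\lm\zeta}]=o(1/\lm)$. Fix $x_0\in V$. The computation at the beginning of the proof of Lemma~\ref{rates}, for a single node with source $\PP_{x_0}$, shows that
$$\Phi_\lm(x,y)+\frac{h_\lm(x)\Phi_\lm(x_0,y)}{1-h_\lm(x_0)}$$
is an honest resolvent. The second term is $o(\lm^{-2})$, so this resolvent realizes $(b,d)$.
\end{proof}

\section{Special cases and examples}\label{Examples}

In this section we evaluate the conditions in some concrete situations. For $S=\emptyset$, the first corollary is the theorem of Williams \cite{Wil2}.

\begin{coro}
Let $(b,d)$ be a graph over $V$ with $I\ne\emptyset$ such that $d$ is bounded on $S$. Then it has a realization, and even an honest one, if and only if the following hold:
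\begin{itemize}
\item $\sum_{y\in S}b(a,y)<\infty$ for all $a\in I$.
\item $\sum_{y\in I}\min\{b(a,y),b(i,y)\}<\infty$ for all $a\ne i$ in $I$.
\item There are distinct $x_k\in I$, $k\in\N$, with $b(a,x_k)\to0$ for all $a\in I$.
\end{itemize}
\end{coro}

\begin{proof}
The minimal chain does not explode, and summing \eqref{adjoint} over $y$ shows that there is no non-trivial entrance law. So no vertex is approachable. Moreover, $\EE_x[e^{-\zeta}]$ is bounded away from $1$ on $S$. Hence $\cT$ is the first condition. If it holds, then $\BB_a(\chi=a)<\infty$, so there are no return laws and hence no barriers. Off $a$, the measure $\nu_a$ differs from $b(a,\cdot)|_I$ by a finite measure. Therefore $\cN$ and $\cS$ are the second and the third condition.
\end{proof}

The next corollary applies in particular to the locally summable weights of \cite{KL,HKLW}.

\begin{coro}
Let $(b,d)$ be a graph over $V$ with $\sum_yb(x,y)<\infty$ for all $x$. If $I$ is infinite, then $(b,d)$ has an honest realization.
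\end{coro}

\begin{proof}
Each $\BB_a$ is finite. So $\cT$ holds, $\cN$ holds with $U=\{a\}$, and $\cS$ holds with distinct $x_k\in I$ and $A_k=\{x_k\}$.
\end{proof}

In the following examples, all weights which are not mentioned are zero, and the minimal chain does not explode.

\medskip

\textbf{Example 1} (Condition $\cS$ and return laws). Let $I=\{a\}$ and $S=\N$, with $b(a,n)=w_n$, $d(n)=q_n>0$ and $b(n,a)=(1-p_n)q_n$, where $0\le p_n\le1$. Then $\nu_a(\{n^\dagger\})=w_np_n$, and there are no non-trivial entrance laws. By Theorem~\ref{main}, the graph is realizable if and only if $\sum_nw_n/(1+q_n)<\infty$ and one of the following holds:
\begin{itemize}
\item Along some subsequence $q_n\to\infty$, $p_n\to1$ and $w_n\to0$. This is $\cS$.
\item $\sum_nw_n=\infty$ and $\sum_nw_np_n<\infty$. This says that $a$ has a return law.
\end{itemize}
Neither implies the other. The case $w\equiv1$, $p\equiv0$ is Kolmogorov's example.

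\medskip

\textbf{Example 2} (An approachable vertex). The graph of Example~1 with $w\equiv p\equiv1$ and $q_n=2^n$ is not realizable. For each $k\in\N$ attach a ray $y_{k,1},y_{k,2},\dots$ with $b(y_{k,n},y_{k,n-1})=d(y_{k,n})=k2^n$, where $y_{k,0}:=a$. This does not change $\nu_a$. So $\cS$ still fails, and $a$ has neither a return law nor a barrier. But the descent from infinity along the $k$th ray is an entrance law of mass one, with mean lifetime $1/k$ and exit $a$. Thus $a$ is approachable, and the enlarged graph has an honest realization.

\medskip

\textbf{Example 3} (A barrier). Let $I=\{a\}\cup\N$, with $b(a,j)=1$ and $b(j,a)=r_j$ for $j\in\N$. Attach to each $j$ its own copy of Kolmogorov's example with $q_n=2^n$. Then $\cT$ and $\cN$ hold and $\cS$ fails. The only return law at $j$ is $\BB_j$. The vertex $a$ has no return law and is not approachable. With $\gamma:=\sum_n(1+2^n)^{-1}$, inequality \eqref{barrier} reads
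$$r_j(1-g(j))\ge(1+\gamma)g(j).$$
Hence $a$ has a barrier, and the graph is realizable, if and only if $\sum_j(1+r_j)^{-1}<\infty$.

\appendix

\section{The Ray--Knight process of a resolvent}\label{Ray}

We state the standard facts used in \eqref{mono} and in Section~\ref{Necessity}. For the compactification and the jumps of the process see \cite[Chapter III]{RW1} and \cite{Wil2}. For excursions see \cite{Ito} and \cite[Chapter VI]{RW2}.

Let $R$ be a resolvent on $V$ with graph $(b,d)$, made honest by an absorbing state $\Delta$. There is a separable metric space $E\supseteq V\cup\{\Delta\}$, which is a Borel subset of the Ray--Knight compactification, and a right continuous strong Markov process $(Y_t,\QQ_\xi)$ on $E$ with $\QQ_\xi(Y_0=\xi)=1$. With $T_y:=\inf\{t>0:Y_t=y\}$, it has the following properties.

\begin{itemize}
\item[(A1)] For each $t>0$ and each starting point, $Y_t\in V\cup\{\Delta\}$ almost surely. The resolvent of $Y$ on $V$ is $R$.

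\item[(A2)] For $y\in V$, the function $u_y(\xi):=\QQ_\xi[e^{-T_y}]$ is the continuous extension of $R_1(\cdot,y)/R_1(y,y)$ to $E$. It equals $1$ exactly at $y$.

\item[(A3)] At $x\in S$ the process waits for an exponential time of rate $d(x)$. It then jumps to $y\in V$ with probability $b(x,y)/d(x)$, and into $E\setminus V$ otherwise.

\item[(A4)] Indexed by the time spent at $x\in V$, the excursions from $x$ form a Poisson point process, stopped at the first excursion of infinite length. Its characteristic measure $\nn_x$ is carried by right continuous paths $(Y_t)_{t\ge0}$ stopped at $T_x>0$. At positive times it is Markov with the transitions of $Y$ stopped at $T_x$. For $y\in V\setminus\{x\}$,
$$\nn_x[1-e^{-\lm T_x}]=d_R^\lm(x),\qquad\nn_x[e^{-\lm T_y};T_y<T_x]=b_R^\lm(x,y).$$
The total mass of $\nn_x$ is $d(x)$. Its restriction to $\{Y_0=y\}$ is $b(x,y)\QQ_y$, stopped at $T_x$.

\item[(A5)] For $x\ne y$ in $V$, the exponential formula for this point process gives
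$$u_y(x)\big(1+\nn_x[1-e^{-T_x}1_{\{T_x<T_y\}}]\big)=\nn_x[e^{-T_y};T_y<T_x],$$
where both integrals are finite. So, with $T=T_x\wedge T_y$, the function $e^{-T}u_y(Y_T)-u_y(x)$ is $\nn_x$-integrable with integral $u_y(x)$.
\end{itemize}

\end{document}
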